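# The large N limit of the perturbative PGL(N) Chern–Simons invariants of cusped hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gang, Kim and Lee conjectured in 2014 that the imaginary part of the two-loop PGL(N) invariant of a hyperbolic 3-manifold M is asymptotic to $N^3\,\mathrm{Vol}(M)/24\pi^2$, and that the higher loop invariants are subleading. We prove this at every loop order, with a power-saving error, for the state-integral invariants of geometrically triangulated cusped manifolds.

## 1. Introduction

Let $M$ be an oriented cusped hyperbolic 3-manifold of finite volume. Fix a geometric ideal triangulation $\mathcal T$, meaning that all shapes have positive imaginary part. A recent preprint of Ge [Ge] shows that one always exists. Choose a primitive curve on each cusp and call it the meridian.

The holonomy of $M$, composed with the irreducible representation $\mathrm{PGL}(2)\to\mathrm{PGL}(N)$, gives a saddle point of the PGL(N) state integral. The formal expansion there has the form
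$$\exp\big(S_0(N)/\hbar+S_1(N)+S_2(N)\hbar+S_3(N)\hbar^2+\cdots\big).$$
The $S_n$ with $n\ge2$ are the Dimofte–Garoufalidis loop invariants [DG] of the PGL(N) gluing equations; we define them in §2. In our conventions $\operatorname{Im}S_0<0$, so this is the saddle called "conjugate" in [GKL2].

From the holography of wrapped M5-branes, Gang, Kim and Lee [GKL1], [GKL2, (3.19)] conjectured that
$$\frac{\operatorname{Im}S_0}{N^3}\to-\frac{\mathrm{Vol}(M)}6,\qquad \frac{\operatorname{Re}S_1}{N^3}\to-\frac{\mathrm{Vol}(M)}{6\pi},\qquad \frac{\operatorname{Im}S_2}{N^3}\to\frac{\mathrm{Vol}(M)}{24\pi^2},$$
and that $\operatorname{Re}S_{2j-1}$ and $\operatorname{Im}S_{2j}$ are $o(N^3)$ for $j\ge2$.

**Previous results.** The statement for $S_0$ is elementary. Gang, Kim and Lee deduced the statement for $S_1$, interpreted as torsion, from a theorem of Menal-Ferrer and Porti [MP]. For $n\ge2$ they gave numerical evidence for several knots. This part of the conjecture is an input to the black hole entropy computation of [BGP]. To our knowledge it had not been proved for any manifold at any order $n\geq2$. Exact free energies of related periodic lattice models are announced in [BKMS], using Baxter's functional relations; we do not use them.

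**Theorem 1.** For every $M$, $\mathcal T$ and choice of meridians as above, there are constants $C_n$ such that
$$\operatorname{Im}S_2(N)=\frac{\mathrm{Vol}(M)}{24\pi^2}N^3+O\big(N^2(\log N)^{C_2}\big),$$
$$S_n(N)=O\big(N^2(\log N)^{C_n}\big)\qquad(n\ge3).$$

This proves all the remaining cases of the conjecture for the state-integral invariants on which it was tested. For $n\ge3$ it bounds both the real and the imaginary part. We make no claim about closed manifolds or about the non-perturbative integral.

**Method.** Garoufalidis and Yoon [GY] showed that loop invariants are asymptotically multiplicative under cyclic covers. Their idea is that translation symmetry diagonalizes the Neumann–Zagier matrices, so that the leading term is a sum of integrals over circle-valued flows on Feynman graphs.

We apply this idea to the rank $N$. Inside each tetrahedron the PGL(N) gluing equations are $\mathbb Z^3$-periodic, and the leading term is a sum of integrals over flows with values in a 3-torus (§5). Two further steps are needed.

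* The periodicity fails at the faces, and the periodic propagator is not summable. We control this with an explicit Green function (§§3–4), inspired by Kenyon's local formula for isoradial graphs [K].
* The flow integrals must be evaluated. We show that their one-point sums satisfy a five-term relation which forces them to vanish (§§6–7).

We write $\tilde O(N^a)$ for $O(N^a(\log N)^C)$. Constants never depend on $N$.

## 2. Definitions

### 2.1. Sites and Lagrangians

For a positively oriented ideal tetrahedron with vertices $w_0,\dots,w_3$, put $[jk]=w_j-w_k$. The shapes
$$z=\frac{[02][13]}{[03][12]},\qquad z'=\frac1{1-z}=-\frac{[03][12]}{[01][23]},\qquad z''=1-\frac1z=\frac{[01][23]}{[02][13]}$$
belong to the edge pairs $01,23$; $02,13$; and $03,12$. Let $Z,Z',Z''$ be their principal logarithms. Put $(f,f',f'')=(Z,Z',Z'')/\pi i$, so that $f+f'+f''=1$.

A *complex* is a collection of ideal tetrahedra in $\mathbb H^3$ that meet along common faces. An example is the universal cover $\tilde{\mathcal T}$.

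A *lattice point* is a function $t$ from the vertices to $\mathbb Z_{\ge0}$, with total $N$ and supported on one tetrahedron. A *site* is a pair $p=(\Delta,s)$, where $s$ is a similar function with total $N-2$ supported on $\Delta$. Each tetrahedron has
$$m=(N^3-N)/6$$
sites. A site carries the shapes of $\Delta$, with the shape of the edge $jk$ placed at the lattice point $s+e_j+e_k$. The sites of $\mathcal T$ are the orbits of sites of $\tilde{\mathcal T}$ under $\Gamma=\pi_1M$.

For a finite set of sites, let $V$ be the space of complex vectors $Y=(X_p,X'_p,X''_p)_p$ with $X_p+X'_p+X''_p=0$. Put
$$\omega(Y,\tilde Y)=\sum_p(X_p\tilde X''_p-X''_p\tilde X_p),\qquad (PY)_p=z'_pX_p+X''_p,\qquad T=\ker P.$$
The space $T$ consists of the infinitesimal variations of the logarithmic shapes. Both $\omega$ and $T$ are invariant under cyclic relabelling of the three shapes. Lagrangians $L$ transverse to $T$ correspond bijectively to symmetric matrices $\Pi$, called *propagators*, by
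$$L=\{Y: X=\Pi PY\}.$$

### 2.2. Gluing equations

Fix a vertex $v$ and $1\le l\le N-1$. The lattice points with $t_v=l$ are the vertices of the regular $(N-l)$-fold subdivision of the link of $v$. We call this subdivision a *level surface*. Each site with $s_v\in\{l-1,l\}$ in a tetrahedron at $v$ supplies one of its triangles, with corner values $X,X',X''$.

The linearized PGL(N) equations of [GGZ, DGG] are as follows.

* *Gluing equations:* the corner values around each vertex of each level torus sum to zero.
* *Meridian equations:* on each level torus, the usual signed sum of corner values along the meridian is zero.

By the symplectic properties proved in [GZ], their solution space $L_N$ is Lagrangian. It is defined over $\mathbb R$. For $Y\in L_N\cap T$ we have
$$0=\omega(Y,\bar Y)=2i\sum_p|X_p|^2\operatorname{Im}z'_p,$$
so $Y=0$. Hence $L_N$ has a propagator $\Pi_N$.

Write $L_N=\{AX+BX''=0\}$ with square matrices $A,B$. The logarithmic shapes satisfy the inhomogeneous equations $Af+Bf''=\nu$, with $\nu$ integral.

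A *potential* is a function $a$ on lattice points. At a site put $a_{jk}=a(s+e_j+e_k)$, and define $\nabla a$ by
$$X=a_{02}+a_{13}-a_{03}-a_{12},\qquad X''=a_{01}+a_{23}-a_{02}-a_{13}.$$
For $a(t)=x^t=\prod_v x_v^{t_v}$ this gives
$$X=x^s(x_0-x_1)(x_2-x_3),\qquad P\nabla a=(z'-Q(x))X,\qquad Q(x)=-\frac{(x_0-x_3)(x_1-x_2)}{(x_0-x_1)(x_2-x_3)}.\tag{1}$$

For the edge $\varepsilon$ of a level surface joining $s+e_v+e_j$ to $s+e_v+e_k$, put
$$d_\varepsilon(a)=a_{jk}-a_{vj}-a_{vk}+a_{vv}.$$
By substitution, each corner value of $\nabla a$ equals $d_{\varepsilon'}(a)-d_\varepsilon(a)$, where $\varepsilon,\varepsilon'$ are the sides of the corner in counterclockwise order. Thus $\nabla a$ satisfies the gluing equation at every interior lattice point of a complex. Its signed corner sum along a path is the difference of the values of $d$ at the two ends.

### 2.3. The loop invariants

With Bernoulli numbers $B_k$ and $B_1=-\frac12$, put
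$$\log\psi(X;z)=-\sum_{k,l\ge0,\ 2k+l\ge3}\frac{B_k\hbar^{k-1}X^l}{k!\,l!}\operatorname{Li}_{2-k-l}(z),$$
$$U(\xi;z)=\log\psi(X;z)+\frac{(1-f'')X}2-\frac{z'(X^2-\xi^2)}{2\hbar},\qquad X=\xi+\frac{\hbar f}2.$$
For a symmetric matrix $\Pi$ define
$$\langle h\rangle=\exp\Big(\frac\hbar2\sum_{p,q}\Pi_{pq}\partial_p\partial_q\Big)h\Big|_{\xi=0},\qquad \Psi=\exp\sum_pU(\xi_p;z_p),\qquad\Phi(\Pi)=\langle\Psi\rangle.$$
Let $(\varphi,\varphi'')$ be a flattening. We need only that it is a real solution of $A\varphi+B\varphi''=\nu$. The loop invariants are given by
$$\sum_{n\ge2}S_n(N)\hbar^{n-1}=\log\Phi(\Pi_N)+\frac\hbar8(f+\varphi)\cdot(f''-\varphi'').\tag{2}$$

To compare this with the usual definition, suppose $B$ is invertible. The series of [DG], in the normalization of [GSW], is the normalized formal Gaussian integral of
$$\exp\Big(-\frac{X^t(\operatorname{diag}z'-B^{-1}A)X}{2\hbar}+\frac{X\cdot(\mathbf 1-B^{-1}\nu)}2+\frac\hbar8\varphi^tB^{-1}A\varphi\Big)\prod_p\psi(X_p;z_p).$$
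Substituting $B^{-1}\nu=B^{-1}Af+f''$ and $X=\xi+\hbar f/2$ gives (2).

One usually makes $B$ invertible by cyclically relabelling shapes at some sites. This changes only $S_2$, and only by a rational number [GSW]. That invariance comes from a one-variable Fourier identity for $\psi$, so it holds for any symmetric $B^{-1}A$, and it extends to singular $B$ by continuity of (2) in the Lagrangian. We may therefore label all sites of a tetrahedron alike.

Write $U=\sum U_{g,d}(z)\hbar^{g-1}\xi^d/d!$. Only terms with $2g+d\ge3$ occur. By Wick's theorem, $\log\Phi$ is a sum over connected graphs $H$ whose vertices carry genera $g$. The *loop order* of $H$ is $n=b_1(H)+\sum g$. Its contribution is
$$\frac{\hbar^{n-1}}{|\operatorname{Aut}H|}\sum_{\text{vertices}\to\text{sites}}\ \prod_{\text{vertices}}U_{g,d}\prod_{\text{edges}}\Pi_{pq}.$$
Similarly,
$$\Upsilon_p=\langle\partial_p\Psi\rangle/\langle\Psi\rangle$$
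is the sum over connected graphs with one leg, whose vertex is placed at $p$. In both sums there are finitely many graphs of each loop order.

## 3. A local Green function

Fix a complex, a site $p=(\Delta,s)$ and a lattice point $t$. Regard the vertices as complex numbers and put
$$R(u)=\prod_v(u-v)^{t_v-s_v},\qquad \alpha=\frac{[01][23]\,R(u)\,du}{\prod_{v\in\Delta}(u-v)},\qquad\beta=\frac{du}{R(u)}.$$
Since $\deg R=2$, both forms are regular at infinity. The poles of $\beta$ are the $v$ with $t_v>s_v$. The poles of $\alpha$ are the $v\in\Delta$ with $t_v\le s_v$. These two sets span disjoint simplices, so a plane in the Klein model strictly separates them.

Call a round disc $D$ *strict* if the poles of $\beta$ are inside it and those of $\alpha$ are outside. Call it *admissible* if simple poles are also allowed on $\partial D$. Let $u\mapsto u^*$ be the reflection in $\partial D$, and put $x_v=(u-v)/(u^*-v)$. For admissible $D$ define
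$$G_p(t)=-\frac1{4\pi^2}\int_D\alpha(u)\wedge\beta(u^*)=-\frac{[01][23]}{4\pi^2}\int_D\frac{x^{t-s}\,du\wedge du^*}{\prod_{v\in\Delta}(u-v)}.\tag{3}$$
This expression is Möbius invariant. If $D$ is strict and $\mathcal I$ is a primitive of $\alpha$ on $D$, Stokes' theorem gives
$$G_p(t)=-\frac1{4\pi^2}\oint_{\partial D}\mathcal I\beta=\frac1{2\pi i}\sum_{v\in D}\operatorname{Res}_v(\mathcal I\beta).\tag{4}$$

Strictly separating affine functions form a convex set, so (4) does not depend on the strict disc. Every admissible disc is a limit of strict ones. Along this limit the integrands in (3) have at worst first-order singularities, so they are uniformly integrable. Hence (3) has the same value for all admissible discs.

Let $K(q,p)$ be the $X$-coordinate of $\nabla G_p$ at the site $q=(\Delta',s')$.

**Lemma 2.** We have $P\nabla G_p=\delta_p$. The kernel $K$ is symmetric, and
$$K(p,p)=-z''f'+f''/z'.$$

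*Proof.* Suppose $q\ne p$, and put $r=s'-s$. Choose $D$ with the following properties:

* vertices of $\Delta'\setminus\Delta$ are inside $D$, and vertices of $\Delta\setminus\Delta'$ are outside;
* a common vertex $v$ is inside, on the boundary, or outside according as $r_v>0$, $r_v=0$, or $r_v<0$.

If $\Delta\neq\Delta'$, take an affine function that separates them and vanishes on each exactly along their common face. Then perturb it to have the prescribed signs at the common vertices, which are affinely independent. If $\Delta=\Delta'$, prescribe the four values directly.

This one disc is admissible for all six lattice points of $q$. Since $x_v$ is a Möbius function of $v$, we have $Q(x)=z'_q$ on $\Delta'$. By (1) and (3), $(P\nabla G_p)_q=0$.

Now take $D$ to be the unit disc. Write the vertices of $\Delta'$ as $c_j$ and those of $\Delta$ as $1/b_j$. The identity
$$x_v-x_w=\frac{(u-u^*)(v-w)}{(u^*-v)(u^*-w)}$$
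gives
$$K(q,p)=(c_0-c_1)(c_2-c_3)(b_0-b_1)(b_2-b_3)\,J,\tag{5}$$
$$J=\frac1{4\pi^2}\int_{|u|<1}(1-|u|^2)^2\prod_{j=0}^3\frac{(u-c_j)^{s'_j}(\bar u-b_j)^{s_j}}{(1-c_j\bar u)^{s'_j+1}(1-b_ju)^{s_j+1}}\,du\wedge d\bar u.$$
This is symmetric under $(c,s')\leftrightarrow(b,s)$, so $K$ is symmetric.

For $q=p$, both $\alpha$ and $\beta$ have two simple poles. Formula (4) gives
$$G_{01}=G_{23}=\frac f2,\qquad G_{02}=G_{13}=-\frac{z''f'}2,\qquad G_{03}=G_{12}=-\frac{f''}{2z'}.$$
The logarithms here are principal, because the argument varies by less than $\pi$ on a disc avoiding $0$ and $\infty$. Hence $(P\nabla G_p)_p=f+f'+f''=1$, and $K(p,p)$ is as stated. ∎

Put $|r|=\sum_v|s'_v-s_v|$ and
$$\Theta(q,p)=\begin{cases}(1+|r|)^{-2}&\text{if }r_v=0\text{ at some common vertex},\\(1+|r|)^{-3}&\text{otherwise.}\end{cases}$$
Let $\rho(p)=\min_{v\in\Delta}s_v$. For fixed $p$ and $\Delta'$, the first case confines $s'$ to at most four planes. Therefore
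$$\sum_{q\in\Delta'}\Theta(q,p)=O(\log N),\qquad\text{and}\qquad\Theta(q,p)\le(1+\rho(p))^{-2}\ \text{ if }\Delta'\ne\Delta.\tag{6}$$

**Lemma 3.** The following hold uniformly in $N,s,s'$.

(a) For fixed $\Delta,\Delta'$, we have $K(q,p)=O(\Theta(q,p))$.

(b) Suppose $\Delta,\Delta'$ are at distance $\delta\ge\log16$. Then $K(q,p)=K_*+O(e^{-5\delta/2}N^{-3})$ with an absolute constant, where $K_*$ does not depend on $s,s'$.

(c) Suppose fixed $\Delta,\Delta'$ share the vertex $v=\infty$, and let $\gamma$ be translation by $\lambda$. For large $|\lambda|$, the number $\Theta=\Theta(q,\gamma p)$ does not depend on $\lambda$, and
$$K(q,\gamma p)=k\lambda^{-2}+O(\Theta|\lambda|^{-3}),$$
where $k=O(\Theta)$ does not depend on $\lambda$.

*Proof.* For $|c|\le c_*<1$ there is $\eta>0$ such that
$$\Big|\frac{u-c}{1-c\bar u}\Big|\le e^{-\eta(1-|u|^2)}\qquad(|u|<1).$$
A common vertex $c$ contributes to the integrand of $J$ the factor
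$$\Big(\frac{u-c}{1-c\bar u}\Big)^{r_v}\frac1{(1-c\bar u)(1-u/c)}.$$
If $r_v\ne0$, one of the $|r_v|$ factors cancels the zero of the denominator in the disc. If $r_v=0$, then $|c|=1$ and the modulus is $|u-c|^{-2}$. So the integrand is at most
$$C(1-|u|^2)^2e^{-\eta|r|(1-|u|^2)}\prod_{|c_j|=1}|u-c_j|^{-2}.$$
For $|c|=1$, the angular mean of $|u-c|^{-2}$ is $(1-|u|^2)^{-1}$. The vertices on the circle are distinct, so $J=O(\Theta)$. For fixed $\Delta,\Delta'$ only finitely many discs are needed, one for each sign pattern. This proves (a).

For (b), normalize the common perpendicular so that $|c_j|,|b_j|\le e^{-\delta/2}$. On the polydisc $|c_j|,|b_j|\le\frac12$, the function $J$ is holomorphic and $O(N^{-3})$. Its value at the origin does not depend on $s,s'$. By Cauchy's estimate,
$$J=J(0)+O(e^{-\delta/2}N^{-3}).$$
The prefactor in (5) is $O(e^{-2\delta})$.

For (c), apply the map $w\mapsto cw/(w-\lambda)$, with $c=\frac12,1,2$ according as $r_v>0$, $r_v=0$, $r_v<0$. The common vertex goes to $c$. The other six parameters $c_j,b_j$ are holomorphic functions of $1/\lambda$ vanishing at $0$. As a function of these six parameters, $J$ is holomorphic and $O(\Theta)$ on a fixed polydisc. The prefactor is a constant times $\lambda^{-2}$, plus $O(|\lambda|^{-3})$. Cauchy's estimate applies again. ∎

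When $\Delta'=\Delta$, the kernel depends only on $z$ and $r$, and we write it as $K_z(r)$. The proofs of Lemmas 2 and 3(a) then apply to all $r\in\mathbb Z^4$ with sum zero. In particular $K_z\in\ell^2$. Constant-coefficient difference operators commute, so (1) and $P\nabla G_p=\delta_p$ give
$$K_z(r)=\int_{\mathbb T}\frac{x^r\,dx}{z'-Q(x)},\qquad\mathbb T=(S^1)^4/S^1,\tag{7}$$
with normalized Haar measure. The cross-ratio $Q$ is real on $\mathbb T$, so the integrand is bounded by $1/\operatorname{Im}z'$.

## 4. The propagator of M

Fix finitely many tetrahedra, and let $K^0$ be the block-diagonal matrix with blocks $K_z(s'-s)$. Call a sequence of symmetric matrices $\Pi$ on their sites *regular* if
$$\max_p\sum_q|\Pi_{qp}|=O(\log N),\qquad \Pi_{qp}-K^0_{qp}=O\big((1+\rho(p))^{-2}\big).\tag{8}$$
For a finite complex, $K$ is regular by Lemma 3(a) and (6). It is the propagator of the Lagrangian spanned by the vectors $\nabla G_p$.

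**Proposition 4.** The sequence $\Pi_N$ is regular.

*Proof.* We construct $\Pi_N$ as a Poincaré series.

*Step 1: counting.* Fix a simplex $\sigma$ of $\tilde{\mathcal T}$. We claim that $O(R^2e^{2R})$ tetrahedra lie within distance $R\geq1$ of $\sigma$ and share no vertex with it.

Choose disjoint $\Gamma$-invariant horoballs so that each simplex meets only those at its own vertices. Fix $o\in\sigma$. A tetrahedron within distance $R$ of $o$ that shares no vertex with $\sigma$ has a horoball at distance in $[j,j+1)$ from $o$, for some $0\le j\le R+C$. There are $O(e^{2j})$ such horoballs, since they contain disjoint unit balls within distance $j+3$ of $o$.

Normalize one of them to be the region of height at least $1$ in upper half-space. The $R$-ball about $o$ projects into a disc of radius $e^{R-j}$. It therefore meets $O((1+e^{R-j})^2)$ tetrahedra at that cusp. Summing over $j$ gives $O(Re^{2R})$.

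Finally, the relevant points $o\in\sigma$ have depth at most $R$ in the horoballs of $\sigma$. That part of $\sigma$ is covered by $O(R)$ unit balls. This proves the claim. In particular, the errors in Lemma 3(b) have sum $O(N^{-3})$.

*Step 2: a summation method.* Let $\Gamma_v$ be the stabilizer of a vertex $v$, and let $\mu_v\in\Gamma_v$ be its meridian. Consider two kinds of function on $\Gamma$:

* absolutely summable functions;
* functions supported on one coset $\Gamma_v\gamma_0$ that are absolutely summable on each $\langle\mu_v\rangle$-orbit and have absolutely summable orbit sums.

Let $\mathcal E$ be their linear span. Summing the second kind orbit by orbit defines a linear functional $\sum^*$ on $\mathcal E$. It is well defined because distinct cosets share at most one element. It is invariant under left translation.

On a cusp lattice, the function $\lambda^{-2}$ for $\lambda\neq0$ is of the second kind, since
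$$\sum_{j\in\mathbb Z}(\lambda+j\mu)^{-2}=(\pi/\mu)^2\sin^{-2}(\pi\lambda/\mu).$$

*Step 3: the series.* Fix a site $p$ in $\Delta$, and put
$$a=G_p-m^{-1}\sum_{p'\in\Delta}G_{p'}.$$
For a site $q$ in $\Delta'$, define
$$Y_q=\sum\nolimits^*_\gamma(\nabla\gamma a)_q.$$
The summand lies in $\mathcal E$. Indeed, the $\gamma$ for which $\gamma\Delta$ shares a vertex with $\Delta'$ form finitely many cosets, on which Lemma 3(c) applies. For all but finitely many other $\gamma$, Lemma 3(b) applies and the term $K_*$ cancels.

The vector $Y$ is $\Gamma$-invariant and satisfies the gluing equations. On $M$ it satisfies
$$PY=\delta_p-m^{-1}\mathbf 1_\Delta.$$

*Step 4: the meridian equations.* Let $\varepsilon$ be an edge of a level surface at $v$ that lies in a triangle $\sigma=\{v,j,k\}$ of $\tilde{\mathcal T}$. Put $d(\gamma)=d_\varepsilon(\gamma a)$. Up to sign, the meridian sum of $Y$ is
$$\sum\nolimits^*_\gamma\big(d(\mu_v^{-1}\gamma)-d(\gamma)\big).$$
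Split this according to whether $v\in\gamma\Delta$. Both parts of $\Gamma$ are invariant under $\mu_v$.

If $v\notin\gamma\Delta$, then $d_\varepsilon(G_{\gamma p})$ is given by (5) with $(c_0,c_1,c_2,c_3)=(v,j,v,k)$ and $s'_2=0$. This is because $d_\varepsilon$ has symbol $(x_v-x_j)(x_v-x_k)$. The proofs of Lemma 3(b) and (c) apply unchanged, with $\sigma$ in place of $\Delta'$. So the restriction of $d$ to this part lies in $\mathcal E$, and it contributes zero by translation invariance.

The part with $v\in\gamma\Delta$ consists of finitely many cosets of $\Gamma_v$. On each, $G_{\gamma p}(t)\to0$ as $\gamma\to\infty$, for every fixed $t$ supported on $\sigma$. To see this, use the coordinates of Lemma 3(c), with $c=\frac12$ if $t_v$ exceeds the exponent of $\gamma p$ at $v$, and $c=2$ otherwise. Then (4) is the product of $(b_0-b_1)(b_2-b_3)=O(1/|\lambda|)$ and a contour integral that has a finite limit. Thus $d(\gamma)\to0$, and every orbit sum telescopes to zero.

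Hence $Y\in L_N$.

*Step 5: conclusion.* Take the vector in $L_2$ whose image under $P$ is the indicator of $\Delta$, and repeat it on all sites of each tetrahedron. The resulting bounded vector $Y^0$ lies in $L_N$, because each level torus is a regular subdivision of the cusp triangulation. So the $p$-th column of $\Pi_N$ is the $X$-part of $Y+Y^0/m$.

Choose one lift of each tetrahedron. Lemma 3, Step 1 and (6) give
$$|(\Pi_N)_{qp}-K^0_{qp}|\le CN^{-3}\log N+C\sum_\gamma\Theta(q,\gamma p).$$
Here $\gamma$ runs over a finite set, independent of $N$, with $\gamma\Delta\ne\Delta'$. Now (6) gives (8). ∎

## 5. Flow integrals

Let $H$ be a connected graph without bridges. Place its vertices in the lattice $\{r\in\mathbb Z^4:\sum r_j=0\}$, with one vertex at $0$, and consider the sum of $\prod_eK_z(r_e)$ over all placements.

The placements whose longest edge has length in $[R,2R)$ contribute $\tilde O(R^{-2})$ in absolute value. Indeed, that edge has weight $O(R^{-2})$, and we can sum over a spanning tree that avoids it. So the sum converges absolutely. By (7), it equals
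$$\int_{H_1(H;\mathbb T)}\prod_e\frac1{z'-Q(x_e)}.\tag{9}$$
This is an integral over $\mathbb T$-valued flows on $H$, as in [GY]. For trigonometric polynomials the identity is orthogonality of characters. It passes to the limit along Fejér means, because each $x_e$ is Haar distributed when $H$ has no bridges.

Multiply (9) by $\prod U_{g,d}(z)/|\operatorname{Aut}H|$ and sum over the connected bridgeless graphs of loop order $n$. Call the result $F_n(z)$ for graphs without legs, and $\tau_n(z)$ for graphs with one leg. Graphs with one vertex and no edges are included. Both functions are holomorphic on the upper half-plane.

**Proposition 5.** Let $\Pi$ be regular, and suppose that $\tau_k\equiv0$ for $1\le k<n$. For fixed numbers $\dot X_\Delta$, repeated on the sites of $\Delta$,
$$[\hbar^{n-1}]\sum_p\dot X_p\Upsilon_p=m\sum_\Delta\dot X_\Delta\tau_n(z_\Delta)+\tilde O(N^2).$$
If $n\geq2$, then also
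$$[\hbar^{n-1}]\log\Phi(\Pi)=m\sum_\Delta F_n(z_\Delta)+\tilde O(N^2).$$

*Proof.* By (8) and summation over a spanning tree, any connected graph with one vertex pinned has absolute weight $\tilde O(1)$. Also
$$\sum_p(1+\rho(p))^{-2}=O(N^2).$$

Let $H$ be bridgeless. Replace $\Pi$ by $K^0$ one edge at a time. To bound each error, pin an endpoint of that edge and use a spanning tree that avoids the edge. By (8), the total absolute error is $\tilde O(N^2)$.

All vertices now lie in one tetrahedron. Pin one of them at $p$ and extend the sum to the whole lattice. Each added placement has an edge of length at least a constant times $\rho(p)$. The error is therefore $\tilde O(1)(1+\rho(p))^{-2}$.

So the bridgeless graphs give the stated main terms. The same estimates show that the sum $\tau_k^N(p)$ of the bridgeless graphs of order $k$ with a leg at $p$ satisfies
$$\sum_p|\tau_k^N(p)-\tau_k(z_p)|=\tilde O(N^2).\tag{10}$$

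Cutting all bridges expresses the remaining graphs as trees whose nodes carry sums of bridgeless graphs. Each such tree has a leaf that does not contain the external leg. This leaf carries $\tau^N_k$ for some $k\ge1$. Moreover $k<n$, because a graph of loop order zero has at least three legs. By (10) and the hypothesis, the leaf has $\ell^1$-norm $\tilde O(N^2)$. The rest of the tree contributes $\tilde O(1)$. ∎

## 6. Two symmetries

For a Lagrangian $L$ transverse to $T$ and a vector $\dot Y\in T$, put
$$I(L,\dot Y)=\sum_p\dot X_p\Upsilon_p.$$

### 6.1. Elementary moves

Consider a strictly convex ideal bipyramid. Let $W_j,W'_j,W''_j$, for $j\in\mathbb Z/3$, be the logarithmic shapes of the three tetrahedra around its axis, with $W_j$ on the axis. Then $\sum W_j=2\pi i$. The two tetrahedra of the other triangulation have logarithmic shapes
$$Z_j=W''_{j-1}+W'_j,\qquad\tilde Z_j=W'_{j-1}+W''_j,\tag{11}$$
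the second triple being in reverse cyclic order.

An *elementary move* exchanges three sites having the first shapes with two sites having the second, and leaves all other sites unchanged. Let $V_3,V_2$ be the two spaces. Let $\mathcal C\subset V_3$ be the hyperplane where the three axis coordinates sum to zero.

The linear formulas (11) define a surjection $\pi:\mathcal C\to V_2$ that preserves $\omega$. Its kernel $\mathcal C^\perp$ is spanned by the vector equal to $(0,1,-1)$ at each of the three sites. It maps $T_3\cap\mathcal C$ isomorphically onto $T_2$. Consequently $L\mapsto\pi^{-1}L$ identifies the Lagrangians of $V_2$ with the Lagrangians contained in $\mathcal C$, and it preserves transversality to $T$ in both directions.

**Lemma 6.** The quantity $I$ is unchanged by cyclic relabelling of shapes. For an elementary move and $\dot Y\in T_3\cap\mathcal C$,
$$I(\pi^{-1}L,\dot Y)=I(L,\pi\dot Y).$$

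*Proof.* We use Dimofte's operator form of the gluing equations [D]. Let $\mathcal W$ be the Weyl algebra with $[\eta_p,\xi_p]=\hbar$, completed for the grading $\deg\xi=\deg\eta=1$, $\deg\hbar=2$. Identify $\xi,\eta$ with the linear forms $X,X''$. Put $\kappa=1+\hbar/2\pi i$ and
$$\hat Z=\kappa Z+\xi,\qquad\hat Z'=\kappa Z'-\xi-\eta,\qquad\hat Z''=\kappa Z''+\eta.$$
These sum to $\pi i+\hbar/2$, and $[\hat Z,\hat Z']=[\hat Z',\hat Z'']=[\hat Z'',\hat Z]=\hbar$.

Let $\eta$ act as $\hbar\partial_\xi-z'\xi$, and put $E(w)=\langle w\Psi\rangle/\langle\Psi\rangle$. Then $E(1)=1$, and for all $w\in\mathcal W$:

1. $E(\ell w)=0$ for each linear form $\ell$ vanishing on $L$;
2. $E(w\mathcal O_p)=0$, where $\mathcal O=e^{\hat Z''}+e^{-\hat Z}-1$.

Property 1 is Gaussian integration by parts, $\langle(\xi-\hbar\Pi\partial)h\rangle=0$. For property 2, put $h=\exp(U-z'\xi^2/2\hbar)$. The generating function of the Bernoulli numbers gives
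$$z''e^{\hbar f''/2}h(\xi+\hbar)=\big(1-z^{-1}e^{-\xi-\hbar f/2}\big)h(\xi),$$
which says that $\mathcal O_p\Psi=0$.

These properties determine $E$ among continuous $\mathbb C[[\hbar]]$-linear functionals. Indeed, the leading term of $\mathcal O_p$ is $z''_p(\eta_p+z'_p\xi_p)$. By transversality, these forms and the forms $\ell$ together span $V^*$. Reordering therefore writes any homogeneous element as a scalar, plus terms $\ell w$ and $w\mathcal O_p$, plus terms of higher degree.

Let $Y_E\in L[[\hbar]]$ have coordinates $X=E(\xi)$ and $X''=E(\eta)$. Then $PY_E=\hbar\Upsilon$, so
$$\hbar I(L,\dot Y)=\omega(\dot Y,Y_E).$$
It suffices to show that the vectors $Y_E$ correspond under the two operations.

For cyclic relabelling this follows from uniqueness and the identity
$$e^{\hat Z}\mathcal O=-(e^{\hat Z}+e^{-\hat Z'}-1).$$
In particular, all three cyclic versions of $\mathcal O$ annihilate $\Psi$.

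For an elementary move, put $\hat C=\sum\hat W_j-2\pi i\kappa$. This is the linear form defining $\mathcal C$. Using (11) for two of the three shapes at each new site gives a homomorphism $\mathcal W_2\to\mathcal W_3$, whose image commutes with $\hat C$. On the side with three sites,
$$\begin{aligned}(e^{\hat Z_1}+e^{-\hat Z_2}-1)\Psi
&=\big(e^{\hat W'_1}(1-e^{-\hat W_3})+(1-e^{\hat W'_1})(1-e^{\hat W_2})-1\big)\Psi\\
&=\big(-e^{-\hat W_3}e^{\hat W'_1}-e^{\hat W_2}e^{-\hat W''_1}\big)\Psi\\
&=(e^{\hat C}-1)\,e^{-\hat W_3}e^{\hat W'_1}\Psi.\end{aligned}$$
The last line uses $e^{\hat W_1}e^{\hat W'_1}=-e^\hbar e^{-\hat W''_1}$. The same computation applies to the other new site.

Thus the pullback of $E_3$ satisfies properties 1 and 2, and so equals $E_2$. Hence $\pi Y_{E_3}=Y_{E_2}$. ∎

### 6.2. The move at rank N

**Proposition 7.** Give each of the two triangulations of a strictly convex ideal bipyramid the propagator $K$. Let $\dot Y$ be induced by any variation of the five vertices. Then the two values of $I$ agree for every $N\ge3$.

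*Proof.* We factor the change of triangulation into elementary moves, as in [DGG], and keep track of the Lagrangian.

*The moves.* Let $0,1$ be the apices and $2,3,4$ the equatorial vertices. Let $\Delta_j$ be the tetrahedron that omits $j$. Allow all lattice points $t\in\mathbb Z^5_{\ge0}$ with total $N$. Allow all sites $(j,s)$ with $s\in\mathbb Z^5_{\ge0}$ of total $N-2$. Such a site has the shapes of $\Delta_j$ and the six lattice points $s+e_k+e_l$, where $kl$ is an edge of $\Delta_j$. The ordinary sites are those with $s_j=0$.

We use two kinds of elementary move.

* $\mathrm A_s$, for $s$ of total $N-2$, replaces $(0,s),(1,s)$ by $(2,s),(3,s),(4,s)$.
* $\mathrm B_y$, for $y\geq0$ of total $N-3$, replaces the sites $(j,y+e_j)$ with $j=2,3,4$ by those with $j=0,1$.

Call $s_0+s_1$ the *height* of $s$. Start with the ordinary sites of $\Delta_0,\Delta_1$. For $h=0,1,2,\dots$, perform all $\mathrm A_s$ of height $h$, and then all $\mathrm B_y$ of height $h$.

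Each move is available when it is needed. A site $(0,s)$ is either initial or produced by $\mathrm B_{s-e_0}$ in the previous round, and likewise for $(1,s)$. The inputs of $\mathrm B_y$ are produced in the current round. At the end, exactly the ordinary sites of $\Delta_2,\Delta_3,\Delta_4$ remain.

For any potential $a$ and any move, $\nabla a$ lies in $\mathcal C$ on the side with three sites, and $\pi$ maps it to $\nabla a$ on the other side. For $\mathrm A_s$, this is the linearization of the monomial identities between the cross-ratios of five points, with $a(s+e_k+e_l)$ in place of $\delta\log[kl]$. For $\mathrm B_y$, use $a(y+\mathbf 1-e_k-e_l)$ instead, and recall that opposite edges have equal shapes. By (11), the vectors $\dot Y$ are compatible with the moves in the same way.

*Boundary values.* Call $t$ a *boundary point* if it is supported on a face of the bipyramid. By strict convexity, an affine function can have any prescribed signs on such a face while being negative at the other vertices. So (3) defines $G_{(j,s)}(t)$ for all sites and all boundary points.

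For the five sites of $\mathrm A_s$, the integrands are nonzero constant multiples of
$$(u-w_j)\,x^{t-s}\Big/\prod_{k=0}^4(u-w_k).$$
One disc is strict for all five: it contains exactly the vertices with $t_k>s_k$. For the five sites of $\mathrm B_y$, the integrands are nonzero constant multiples of
$$(u^*-w_j)\,x^{t-y}\Big/\prod_{k=0}^4(u-w_k).$$
One disc is admissible for all five: put $w_k$ inside, on the boundary, or outside according as $t_k-y_k\ge2$, $=1$, or $\le0$.

In each case the boundary values of any two of the five Green functions span those of the other three. Therefore the boundary values of all the Green functions lie in the span of those of the initial sites. Let $\mathcal A$ be the space of all potentials whose boundary values lie in this span.

*The Lagrangians.* At the initial stage, $\nabla\mathcal A$ is spanned by the Lagrangian $L$ of $K$ and the vectors $\nabla\delta_t$ for interior points $t$ of $\Delta_0\cup\Delta_1$. The number $\omega(Y,\nabla\delta_t)$ is the gluing sum of $Y$ at $t$, which vanishes for $Y=\nabla G_p$. So $\nabla\delta_t\in L^\perp=L$, and $\nabla\mathcal A=L$.

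We claim that the spaces $\nabla\mathcal A$ at successive stages are Lagrangians related as in Lemma 6. For a move $\mathrm B_y$ this is immediate: the old space is a Lagrangian contained in $\mathcal C$, and the new one is its image under $\pi$.

For a move $\mathrm A_s$ of height $h$, we must check that the new space contains $\ker\pi$. Take $t=s+e_0+e_1$. This is not a boundary point, so $\delta_t\in\mathcal A$. It belongs to no current site other than the three new ones:

* A current site $(j,s')$ with $j\ge2$ has height at most $h$. It can contain $t$, which has height $h+2$, only if $s'=s$.
* A current site $(0,s')$ is either initial or of height $h$. In the first case its points have $t_0=0$. In the second they have height at most $h+1$. The same applies to $(1,s')$.

So $\nabla\delta_t$ spans $\ker\pi$, which proves the claim.

At the final stage, $\nabla\mathcal A$ is a Lagrangian that contains $\nabla G_p$ for every final site $p$. It is therefore the Lagrangian of $K$. Lemma 6, applied to each move, finishes the proof. ∎

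## 7. Evaluation of the flow integrals

**Lemma 8.** Let $\theta$ be a holomorphic 1-form on the upper half-plane that is invariant under $z\mapsto z'$. Suppose that
$$\theta(z)+\theta(w)=\theta(zw)+\theta(z'w'')+\theta(z''w')\tag{12}$$
whenever all five arguments lie in the upper half-plane. Then $\theta=0$.

*Proof.* We use Bol's bound from web geometry [PP]. For five holomorphic functions $y_j$ of two variables with pairwise independent differentials, the local relations $\sum h_j(y_j)\,dy_j=0$ form a space of dimension at most six.

For the five functions in (12), each $y_j$ and $1-y_j$ is a signed monomial in $z,w,1-z,1-w,1-zw$. This gives five independent relations among the ten forms $d\log y_j$ and $d\log(1-y_j)$. The differential of the five-term identity for the Rogers dilogarithm gives a sixth. These six span all relations, so $\theta$ is a linear combination of
$$dZ,\qquad dZ'',\qquad Z\,dZ''-Z''\,dZ.$$

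Cyclic relabelling acts linearly on $(Z-\frac{\pi i}3,\,Z''-\frac{\pi i}3)$, with determinant one and no nonzero fixed vector. Hence
$$\theta=c\Big(\big(Z-\tfrac{\pi i}3\big)dZ''-\big(Z''-\tfrac{\pi i}3\big)dZ\Big)=c\,h(z)\,dZ,$$
where $h=-z'(Z-\frac{\pi i}3)-(Z''-\frac{\pi i}3)$.

If $c\ne0$, setting $w=z$ in (12) gives
$$h(z)=h(z^2)-h(-1/z)\qquad(0<\arg z<\pi/2).$$
Multiply by $1-z$ and let $z\to1$. We obtain $\pi i/3=\pi i/6$, a contradiction. ∎

**Theorem 9.** We have $\tau_n=0$ for all $n\ge1$, and $F_n=0$ for all $n\ge3$. Moreover
$$F_2(z)=\frac1{4\pi^2}\Big(\operatorname{Li}_2(z)+\log z\log(1-z)-\tfrac12\log^2z\Big).$$

*Proof.* *The one-point sums.* Suppose that $\tau_k=0$ for $k<n$, and put $\theta=\tau_n(z)\,dZ$.

Apply Proposition 5 to a single tetrahedron with propagator $K$. Cyclic relabelling only rescales the functions $G_p$, so it preserves their Lagrangian. Use Lemma 6, divide by $m$, and let $N\to\infty$. This shows that $\theta$ is cyclically invariant.

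In the same way, Propositions 5 and 7 give (12). Its five arguments are the shapes of the five tetrahedra of a bipyramid, up to cyclic relabelling. Lemma 8 now gives $\tau_n=0$. By induction, all $\tau_n$ vanish.

For $n=1$ the conclusion reads
$$zz'^2K_z(0)=z'-z'f-f'',\tag{13}$$
which can also be checked directly from Lemma 2.

*The derivative of $F$.* Put $F=\sum F_n\hbar^{n-1}$ and $\tau=\sum\tau_n\hbar^{n-1}$. The definition of $\psi$ gives
$$(\partial_Z-\partial_X)\log\psi=\frac{zz'^2X^2}{2\hbar}-\frac{z'-1}2.$$
Using $\partial_Zz'=zz'^2$ and $\partial_ZZ''=-z'$, we get
$$\partial_ZU=\kappa\,\partial_\xi U+\frac{zz'^2}{2\hbar}\xi^2+\frac{\kappa z'f+f''-z'}2.\tag{14}$$

Differentiate the graph sum for $F$. The first term of (14) attaches a leg and contributes $\kappa\tau$. The last term contributes only to the graph with no edges.

The middle term gives the bridgeless graphs with one marked bivalent vertex. These cancel the derivatives of the edges, because
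$$\partial_Z(z'-Q)^{-1}=-zz'^2(z'-Q)^{-2}.$$
The only exception is a single loop at the marked vertex, which contributes $\frac12zz'^2K_z(0)$. By (13),
$$\partial_ZF=\kappa\tau+\frac{(\kappa-1)z'f}2=-\frac{\hbar\,z'Z}{4\pi^2}.$$
This proves the formulas for $F_n$ up to additive constants.

*The constants.* Let $z=i\epsilon$ with $\epsilon\downarrow0$. Then $|z'-Q|\ge c(\epsilon+|Q-1|)$ for some $c>0$. Since
$$|Q-1|\ge\tfrac14|x_0-x_2|\,|x_1-x_3|,$$
the set $\{|Q-1|<\delta\}$ has measure $O(\delta\log(1/\delta))$ for small $\delta$. Hence $(z'-Q)^{-1}$ has supremum $O(1/\epsilon)$ and $L^1$-norm $O(\log^2\epsilon)$.

For $d\ge2$ we have $U_{g,d}=O(\epsilon|\log\epsilon|^C)$. In a bridgeless graph with $k$ vertices and at least one edge, every vertex has $d\ge2$. In (9), use the supremum bound on the $k-1$ edges of a spanning tree, and integrate freely over the other edges. The graph then contributes $O(\epsilon|\log\epsilon|^C)$, which tends to zero.

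So, coefficient by coefficient,
$$F=U(0;z)+o(1)=\frac{\hbar f^2}8+o(1)=-\frac{\hbar\log^2z}{8\pi^2}+o(1).$$
All the additive constants are therefore zero. ∎

**Proof of Theorem 1.** By Propositions 4 and 5 and Theorem 9, for every $n\ge2$,
$$[\hbar^{n-1}]\log\Phi(\Pi_N)=m\sum_\Delta F_n(z_\Delta)+\tilde O(N^2).$$
For $n\ge3$ the main term vanishes, and (2) gives $S_n(N)=\tilde O(N^2)$.

For $n=2$, recall that an ideal tetrahedron has volume
$$\operatorname{vol}(z)=\operatorname{Im}\operatorname{Li}_2(z)+\log|z|\arg(1-z).$$
Thus
$$4\pi^2\operatorname{Im}F_2(z)=\operatorname{vol}(z)+\arg z\,\log|z''|.$$

It remains to compute the flattening term of (2). The vectors $(\operatorname{Im}f,\operatorname{Im}f'')$ and $(\varphi-\operatorname{Re}f,\ \varphi''-\operatorname{Re}f'')$ both lie in $L_N$, so they are $\omega$-orthogonal. It follows that
$$\tfrac18\operatorname{Im}\big[(f+\varphi)\cdot(f''-\varphi'')\big]=\tfrac14\operatorname{Re}f\cdot\operatorname{Im}f''=-\frac m{4\pi^2}\sum_\Delta\arg z_\Delta\,\log|z''_\Delta|.$$
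Adding the two contributions gives
$$\operatorname{Im}S_2(N)=\frac m{4\pi^2}\sum_\Delta\operatorname{vol}(z_\Delta)+\tilde O(N^2)=\frac{\mathrm{Vol}(M)}{24\pi^2}N^3+\tilde O(N^2).\qquad∎$$

## References

* [BGP] F. Benini, D. Gang, L. Pando Zayas, *Rotating black hole entropy from M5-branes*, arXiv:1909.11612.
* [BKMS] V. Bazhanov, R. Kashaev, V. Mangazeev, S. Sergeev, *Quantum dilogarithms and new integrable lattice models in three dimensions*, arXiv:2512.23338.
* [D] T. Dimofte, *Quantum Riemann surfaces in Chern–Simons theory*, arXiv:1102.4847.
* [DG] T. Dimofte, S. Garoufalidis, *The quantum content of the gluing equations*, arXiv:1202.6268.
* [DGG] T. Dimofte, M. Gabella, A. Goncharov, *K-decompositions and 3d gauge theories*, arXiv:1301.0192.
* [Ge] H. Ge, *Geometric ideal triangulations of hyperbolic 3-manifolds*, arXiv:2609.27635.
* [GGZ] S. Garoufalidis, M. Goerner, C. Zickert, *Gluing equations for PGL(n,C)-representations of 3-manifolds*, arXiv:1207.6711.
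* [GKL1] D. Gang, N. Kim, S. Lee, *Holography of wrapped M5-branes and Chern–Simons theory*, arXiv:1401.3595.
* [GKL2] D. Gang, N. Kim, S. Lee, *Holography of 3d-3d correspondence at large N*, arXiv:1409.6206.
* [GSW] S. Garoufalidis, M. Storzer, C. Wheeler, *Perturbative invariants of cusped hyperbolic 3-manifolds*, arXiv:2305.14884.
* [GY] S. Garoufalidis, S. Yoon, *Asymptotically multiplicative quantum invariants*, arXiv:2211.00270.
* [GZ] S. Garoufalidis, C. Zickert, *The symplectic properties of the PGL(n,C)-gluing equations*, arXiv:1310.2497.
* [K] R. Kenyon, *The Laplacian and Dirac operators on critical planar graphs*, Invent. Math. 150 (2002).
* [MP] P. Menal-Ferrer, J. Porti, *Higher-dimensional Reidemeister torsion invariants for cusped hyperbolic 3-manifolds*, arXiv:1110.3718.
* [PP] J. V. Pereira, L. Pirio, *An Invitation to Web Geometry*, Springer, 2015.
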